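\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Cyl}{Cyl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sys}{sys}
\renewcommand{\Re}{\operatorname{Re}}
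\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Ends of strata and the complex of balanced multicurves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the homology of every stratum of $k$-differentials in Teichm\"uller space relative to its end, in all degrees. Up to a shift, it is the reduced homology of an explicit subset of the curve complex, defined by winding numbers. For 1-forms and quadratic differentials, with arbitrary zeroes and poles, it is concentrated in the middle degree, so these strata satisfy an analog of Harer's duality theorem. The theorem of Boissy and Dozier--Grushevsky--Lee that strata have one end is recovered from degrees zero and one.
\end{abstract}

\maketitle

\section{Introduction}

Fix $k\ge1$ and integers $\mu=(m_1,\dots,m_n)$ with sum $k(2g-2)$, where $n\ge1$ and $2g-2+n>0$. The projectivized \emph{stratum} $\cH^k_g(\mu)\subset\cM_{g,n}$ consists of the pointed Riemann surfaces $(X,z_1,\dots,z_n)$ that carry a meromorphic $k$-differential with divisor $\sum m_iz_i$. It is a smooth closed suborbifold. Its components have dimension $2g-2+n$ if they consist of $k$-th powers of holomorphic 1-forms, and $2g-3+n$ otherwise \cite{kdiff,Sch}.

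For $k=1$, each component of dimension at least two has one end. This is due to Boissy \cite{Boi} for holomorphic forms, and to Dozier and Grushevsky, with Lee, in general \cite{DGL}. The latter authors also ask about the higher homology of the boundary. Chen \cite{ChenConn} derived the meromorphic case from the affineness statement of \cite{ChenAff}, which we will not use. For holomorphic strata, the exhaustion function of Mondello \cite[Prop.~3.17]{Mon} gives information on the end in degrees up to about $g$ less than the dimension.

For $\cM_{g,n}$ itself there is a complete picture, due to Harer \cite{Har}. The homology of Teichm\"uller space relative to its thin part is computed by the curve complex, it is concentrated in one degree, and it is a dualizing module. In this paper we establish the corresponding picture for strata.

\smallskip
Let $S$ be a closed oriented surface of genus $g$ with marked points $z_1,\dots,z_n$, and let $\cT$ be its Teichm\"uller space. A \emph{$k$-framing of type $\mu$} is a homotopy class $\phi$ of nowhere vanishing sections of $K^{k}$ over $S\setminus\{z_1,\dots,z_n\}$ with index $m_i$ at $z_i$. This notion does not depend on the complex structure, and the framings of type $\mu$ form a torsor under $H^1(S;\ZZ)$.

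The \emph{marked stratum} $\cT_\phi\subset\cT$ consists of the surfaces carrying a $k$-differential with divisor $\sum m_iz_i$ in the class $\phi$. It has pure dimension, since $\phi$ determines whether the differential is a $k$-th power. Let $\Gamma_\phi$ be the stabilizer of $\phi$ in the pure mapping class group. Then $\cH_\phi=\cT_\phi/\Gamma_\phi$ is a union of components of $\cH^k_g(\mu)$, and every component lies in some $\cH_\phi$. Being quasi-projective, $\cH_\phi$ has arbitrarily small open neighborhoods of infinity that are collars, that is, products of a compact orbifold with $(0,\infty)$. We write $\cE_\phi\subset\cT_\phi$ for the preimage of a small collar.

The \emph{winding number} $w(c)\in\ZZ$ of an oriented simple closed curve $c$ is the degree of the map $c\to\CC^*$ obtained by evaluating $\phi$ on the tangent vector of $c$. The class $w(c)[c]$ in the homology of the closed surface does not depend on the orientation. View the points of the curve complex of the punctured surface as weighted multicurves $\sum x_c\,c$, with $x_c\ge0$ and $\sum x_c=1$. We call the weights \emph{balanced} if
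\[
 \sum_c x_c\,w(c)\,[c]=0\quad\text{in } H_1(S;\RR).
\]
The balanced points form a polyhedral complex $\cB_\phi$, whose definition is purely topological.

\begin{mthm}
Let $\phi$ be a $k$-framing of any type $\mu$.
\begin{enumerate}
\item There is a map $\cE_\phi\to\cB_\phi$, sending each surface to a balanced weighting of its short geodesics, such that the double mapping cylinder of $\cT_\phi\leftarrow\cE_\phi\to\cB_\phi$ is contractible. There are $\Gamma_\phi$-equivariant isomorphisms
\[
 H_j(\cT_\phi,\cE_\phi;\ZZ)\cong\widetilde H_{j-1}(\cB_\phi;\ZZ)\qquad\text{for all }j,
\]
and $\cT_\phi$ is empty if and only if $\cB_\phi$ is contractible.
\item Suppose $\cT_\phi$ is non-empty, of complex dimension $d$. Then these groups vanish for $j>d$, and $\St_\phi:=\widetilde H_{d-1}(\cB_\phi;\ZZ)$ is free abelian.
\item Suppose in addition that $k\le2$. Then the pair $(\cT_\phi,\cE_\phi)$ is $(d-1)$-connected, $\St_\phi$ is its only non-zero homology group, and
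\[
 H^i(\cH_\phi;\QQ)\cong H_{d-i}(\Gamma_\phi;\St_\phi\otimes\QQ)\qquad\text{for all }i.
\]
If $d\ge3$, then $\cB_\phi$ is homotopy equivalent to a wedge of $(d-1)$-spheres.
\end{enumerate}
\end{mthm}

\begin{rem}
Two special cases locate the statement.
\begin{itemize}
\item For $k=1$ and $d\ge2$, part (3) makes $\pi_0(\cE_\phi)\to\pi_0(\cT_\phi)$ a bijection. Dividing by $\Gamma_\phi$ gives the Main Theorem of \cite{DGL}.
\item If $g=0$, or if $g=1$, $\mu=(0,\dots,0)$ and $\phi$ is the class of $dz^k$, then $\cT_\phi=\cT$ and $\cB_\phi$ is the whole curve complex. Here the statement is Harer's.
\end{itemize}
The balancing equation is the tropical Abel--Jacobi condition familiar from double ramification loci \cite{MW}. The vertices of the curve complex that lie in $\cB_\phi$ are the separating curves and the curves with $w(c)=0$. Calderon and Russell \cite{CR} studied the coarse geometry of graphs of curves of winding number zero, as models for the boundary of marked strata.
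\end{rem}

The proof of (1) uses no compactification and no classification of components. Every $X\in\cT$ carries a flat metric with the cone angles prescribed by $\mu$. As in Veech's work \cite{Vee}, its holonomy is measured by a real cohomology class, which vanishes exactly on $\cT_\phi$. We show that the Hodge norm $\nu$ of this class can be decreased at a definite rate by Teichm\"uller deformations, so that every set $\{\nu\le\varepsilon\}$ is contractible. For small $\varepsilon$ such a set is the union of a neighborhood of $\cT_\phi$ and a very thin part. We then identify the directions in which a surface can degenerate with $\nu$ bounded: they are the balanced ones.

Part (2) applies an argument in the style of Denham and Suciu \cite{DS} to the multi-scale compactification. For (3) we use Morse theory. Our function is built from area and saddle connections, like Mondello's, but we estimate its real Hessian instead of its Levi form.

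\begin{rem}
We do not prove (3) for $k\ge3$. Our index estimate uses the real structure of period coordinates, which is then absent. By (1) and (2), concentration of the homology in degree $d$ is equivalent to the combinatorial assertion that $\widetilde H_j(\cB_\phi;\ZZ)=0$ for $j\le d-2$.
\end{rem}

\section{The holonomy norm}

We fix $\phi$ throughout. The letter $C$ denotes constants depending only on $g,k,\mu$. For $A\subset\cT$, we write $A^{<\delta}$ for the set of surfaces in $A$ whose complete hyperbolic metric, with cusps at the $z_i$, has a closed geodesic shorter than $\delta$.

For $X\in\cT$ the line bundle $L=K_X^k(-\sum m_iz_i)$ has degree zero, so it has a unique compatible flat unitary connection. A flat section is a multivalued meromorphic $k$-differential $\omega_X$ with divisor $\sum m_iz_i$ and monodromy in $U(1)$. Represent $\phi$ by a nowhere vanishing section $s$ of $L$. Let $a_X$ be the harmonic form cohomologous to $\frac1{2\pi}d\arg(s/\omega_X)$. Then
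\[
 s_X=\exp\Big(2\pi i\int a_X\Big)\,\omega_X
\]
is a single-valued section in the class $\phi$. Define
\[
 \nu(X)=\|a_X\|_{L^2},\qquad N_R=\{X\in\cT:\nu(X)\le R\}.
\]
The function $\nu^2$ is smooth and $\Gamma_\phi$-invariant, and $N_0=\cT_\phi$. Changing $\phi$ by a class in $H^1(S;\ZZ)$ changes $[a_X]$ by that class.

There is also a variational description. Write a nowhere vanishing Lipschitz section $s$ in the class $\phi$ locally as $e^{h_1+ih_2}$ times a holomorphic trivialization of $L$. The form $dh_2-*dh_1$ is independent of the trivialization; let $e(s)$ be the square of its $L^2$ norm. With the trivialization $\omega_X$, the function $h_1$ is globally defined and $dh_2$ is closed, of class $2\pi[a_X]$. Hence
\begin{equation}\label{eq:energy}
 e(s)=\|dh_2\|^2+\|dh_1\|^2\ge4\pi^2\nu(X)^2=e(s_X).
\end{equation}

\begin{lm}\label{lm:flow}
For every $\varepsilon>0$ there is a strong deformation retraction of $\cT$ onto $N_\varepsilon$. For $R\ge\varepsilon$ it preserves $N_R$, and it changes hyperbolic lengths on surfaces of $N_R$ by a factor of at most $(R/\varepsilon)^4$. In particular $N_\varepsilon$ is contractible.
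\end{lm}

\begin{proof}
Suppose $\nu(X)>0$, and put $\beta=*a_X$. Let $X_t$ be the complex structure in which $\alpha_t=\beta+ie^{-2t}{*\beta}$ is holomorphic, the star being that of $X$. This is a unit speed Teichm\"uller geodesic with $X_0=X$. The form $\beta$ is harmonic on $X_t$, with norm $e^{-t}\nu(X)$. We claim that
\[
 I(t)=\int_{X_t}a_{X_t}\wedge\beta
\]
is constant.

Let $\Sigma$ consist of the marked points and the zeroes of $\beta$. The function $v=\log|\omega_{X_t}/\alpha_t^k|$ is single-valued and harmonic on $X_t\setminus\Sigma$, with logarithmic singularities. On $X_t\setminus\Sigma$ we have
\[
 d\arg(s_{X_t}/\alpha_t^k)=2\pi a_{X_t}+*_t\,dv .
\]
By Stokes' theorem $\int *_t\,dv\wedge\beta=-\int dv\wedge *_t\beta=0$. Thus $2\pi I(t)$ is the cup product of
\[
 [d\arg(s_{X_t}/\alpha_t^k)]\in H^1(S\setminus\Sigma;2\pi\ZZ)
 \quad\text{and}\quad[\beta]\in H^1(S,\Sigma;\RR).
\]
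The second class is fixed. The first varies continuously in a lattice, so it is fixed too. This proves the claim.

Since $I(0)=\nu(X)^2$, the Cauchy--Schwarz inequality gives $\nu(X_t)\ge e^t\nu(X)$ for all $t\in\RR$, with equality at $t=0$. So $\log\nu$ has derivative $1$ along a unit tangent vector at $X$. The Teichm\"uller norm is continuous and convex. A partition of unity therefore yields a smooth vector field $\xi$ on $\cT\setminus\cT_\phi$ with $\|\xi\|\le2$ and $d\log\nu(\xi)=1$. Its flow is complete: in bounded time a trajectory stays in a compact Teichm\"uller ball, and $\nu$ stays away from zero.

Now flow each $X\notin N_\varepsilon$ along $-\xi$ for time $\log(\nu(X)/\varepsilon)$. A point of $N_R$ moves a distance of at most $2\log(R/\varepsilon)$. By Wolpert's lemma, moving a distance $r$ changes lengths by a factor of at most $e^{2r}$.
\end{proof}

To control $\nu$ in the thin part we need an estimate that is uniform over $\cT$. Let $\varrho$ be the hyperbolic length element, and put $u=\log(|\omega_X|/\varrho^k)$. This is a smooth function on $X^\circ=X\setminus\{z_1,\dots,z_n\}$.

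\begin{lm}\label{lm:gradient}
Let $\{|\zeta|<1\}$ be a disc holomorphically embedded in $X^\circ$, and write $\omega_X=e^{f}d\zeta^k$ on it. Then $|f'(0)|\le C$ and $|\nabla u(0)|\le C$.
\end{lm}

\begin{proof}
The hyperbolic Laplacian of $u$ is $-k$. The integral of the absolute normal derivative of $u$ over a small circle around $z_i$ tends to $2\pi|m_i+k|$. Integrating by parts against $\min(1,\max(0,u-t))$ gives
\begin{equation}\label{eq:flux}
 \int_{\{t<u<t+1\}}|du|^2\le2\pi k(2g-2+n)+2\pi\sum|m_i+k|\qquad\text{for all }t.
\end{equation}

Let $D=\{|\zeta|<1/2\}$ and $\zeta_0\in D$. Lift the embedding to a univalent map $\psi$ into the unit disc uniformizing $X^\circ$, with $\psi(\zeta_0)=0$. Bieberbach's inequality gives $|\nabla\log\varrho(\zeta_0)|=|\psi''/\psi'|(\zeta_0)\le8$. Since $\Re f=u+k\log\varrho$, it follows from \eqref{eq:flux} that
\[
 \int_{D\cap\{|\Re f-t|<1\}}|f'|^2\le C\qquad\text{for all }t.
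\]
So $f(D)$ meets every vertical strip of width $2$ in a set of bounded area. By Bloch's theorem, $f(D)$ contains a disc whose radius is a fixed multiple of $|f'(0)|$. This bounds $|f'(0)|$, and hence $|\nabla u(0)|$.
\end{proof}

\section{Ends of strata and balanced multicurves}

Fix $\ell_0>0$ so small that the primitive geodesics shorter than $\ell_0$ form a multicurve $\sigma(X)$, and that their standard collars are disjoint annuli
\[
 \{\zeta\in\CC/\ZZ:|\Im\zeta|<y_c\},\qquad y_c\ge2 .
\]
The geodesic $c$ is $\RR/\ZZ$, its left side is $\Im\zeta>0$, and $y_c\to\infty$ as its length tends to zero.

Write $\omega_X=e^fd\zeta^k$ on the universal cover of the collar. Then $f(\zeta+1)-f(\zeta)=2\pi i\,w_X(c)$, where $w_X(c)=w(c)-\int_ca_X$. Lemma~\ref{lm:gradient} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:winding}
 |w_X(c)|\le C,\qquad |w(c)-w_X(c)|\le\nu(X)/\sqrt{2y_c}.
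\end{equation}

We will use the following description of the relations among the components of a multicurve $\tau$. One has $\sum_{c\in\tau}r_c[c]=0$ in $H_1(S;\RR)$ exactly when there is a locally constant function $\lambda$ on $S\setminus\tau$ with $r_c=\lambda(\text{left of }c)-\lambda(\text{right of }c)$.

Call a multicurve \emph{good} if it contains the support of a point of $\cB_\phi$, and consider the open set
\[
 \cG=\{X\in\cT:\sigma(X)\text{ is good}\}.
\]
Near any point of $\cG$, a constant balanced weighting supported in $\sigma(X)$ is available. Convex combinations of these are balanced. So a partition of unity gives a continuous map $\sh\colon\cG\to\cB_\phi$ with $\supp\sh(X)\subset\sigma(X)$.

\begin{lm}\label{lm:nerve}
The map $\sh$ is a homotopy equivalence, and it is $\Gamma_\phi$-equivariant up to homotopy.
\end{lm}

\begin{proof}
Let $\Pi$ be the poset of good multicurves, with the upward closed subsets as open sets. For $\tau\in\Pi$ the set $\{X:\sigma(X)\supset\tau\}$ is contractible, by Fenchel--Nielsen coordinates. Hence $\sigma\colon\cG\to\Pi$ is a weak equivalence, because this can be checked over a basis of open sets \cite[Thm.~6]{McC}.

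The complex $\cB_\phi$ meets each simplex in a convex polytope, and its face poset is the subposet $\Pi_0\subset\Pi$ of supports. Open stars are contractible, so $\supp\colon\cB_\phi\to\Pi_0$ is a weak equivalence. Every good multicurve contains a largest element of $\Pi_0$, so $\Pi_0$ is a deformation retract of $\Pi$. Finally, $\supp\circ\sh\le\sigma$, and comparable maps to a poset are homotopic. This proves the first claim. The second holds because any two choices of $\sh$ are joined by a linear homotopy.
\end{proof}

The next two lemmas say that $\nu$ stays bounded only in balanced directions, and that it does stay bounded in those directions.

\begin{lm}\label{lm:thin}
For every $R$ there is $\delta(R)\in(0,\ell_0)$ with $N_R^{<\delta(R)}\subset\cG$.
\end{lm}

\begin{proof}
Otherwise there is a sequence of surfaces $X\in N_R\setminus\cG$ whose systoles tend to zero. After passing to a subsequence, the curves whose lengths tend to zero form a non-empty multicurve $\tau\subset\sigma(X)$ with a fixed dual graph, and all other primitive geodesics have length bounded below. By \eqref{eq:winding} we may also assume that the integers $w(c)$, $c\in\tau$, are fixed. The estimates below are uniform along the sequence.

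Remove the annuli $|\Im\zeta|<y_c-1$ for $c\in\tau$. Any two boundary points of a remaining component are joined by a path of bounded length along which the injectivity radius is bounded below. By Lemma~\ref{lm:gradient}, $u$ is within $O(1)$ of a constant $\lambda$ on the boundary of that component.

In the collar of $c$, the mean of $\Re f$ over the circle $\Im\zeta=y$ is an affine function of $y$ with slope $-2\pi w_X(c)$, while $\varrho$ is even in $y$. Using \eqref{eq:winding}, we get
\[
 \lambda(\text{left of }c)-\lambda(\text{right of }c)=-4\pi y_c\,w(c)+O(\sqrt{y_c}).
\]
Therefore $\sum_{c\in\tau}\big(y_cw(c)+O(\sqrt{y_c})\big)[c]=0$. The relations among the $[c]$ depend only on the dual graph. Dividing by $\sum y_c$ and passing to a subsequential limit gives balanced weights on $\tau$ with sum $1$. So $\sigma(X)$ is good, a contradiction.
\end{proof}

For weights $x_c\ge0$ on $\sigma(X)$, the \emph{grafted} surface $\Gr_xX$ is obtained by inserting a flat cylinder of modulus $x_c$ along each geodesic $c$. It depends continuously on $X$ and $x$. Grafting does not increase the hyperbolic length of a curve that does not cross the support of $x$ \cite[Thm.~3.1]{McM}. Also, the length of $c$ on $\Gr_xX$ is at most $\pi/x_c$.

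\begin{lm}\label{lm:graft}
If the weights $x$ on $\sigma(X)$ are balanced, then $\nu(\Gr_xX)\le C(1+\nu(X))$, however large the weights are.
\end{lm}

\begin{proof}
On the collar of $c\in\sigma(X)$ write $s_X=\exp\big(2\pi iw(c)\zeta+h\big)d\zeta^k$, where
\[
 h=f+2\pi i\int a_X-2\pi iw(c)\zeta
\]
is single-valued. On $|\Im\zeta|\le1$ we have $|f'|\le C$ by Lemma~\ref{lm:gradient}, and $|a_X|\le C\nu(X)$ because $a_X$ is harmonic. Together with \eqref{eq:winding}, this gives $|dh|\le C(1+\nu(X))$ there.

Replace $h$ by $h(0)+\chi(\Im\zeta)(h-h(0))$, where $\chi$ is a fixed cutoff that vanishes near $0$ and equals $1$ outside $(-1,1)$. Doing so for every $c$ gives a section $s$ in the class $\phi$ with $e(s)\le C(1+\nu(X))^2$. Near $c$ it has the form $\kappa_c\,e^{2\pi iw(c)\zeta}d\zeta^k$ for a constant $\kappa_c$.

Since $x$ is balanced, there is a locally constant function $\lambda$ on $X\setminus\sigma(X)$ with
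\[
 \lambda(\text{left of }c)-\lambda(\text{right of }c)=-2\pi w(c)x_c .
\]
Define a section on $\Gr_xX$ as $e^\lambda s$ outside the inserted cylinders. On the inserted cylinder $0\le\Im\zeta\le x_c$, define it as
\[
 e^{\lambda(\text{right of }c)}\,\kappa_c\,e^{2\pi iw(c)\zeta}d\zeta^k .
\]
These formulas agree along both boundary circles. The new section is in the class $\phi$, as one sees by scaling $x$ to zero. It is holomorphic on the inserted cylinders, so its energy is $e(s)$. Now apply \eqref{eq:energy}.
\end{proof}

Let $\Gamma'\subset\Gamma_\phi$ be the subgroup acting trivially on $H_1(S;\ZZ/3)$. It acts freely on $\cT$, and $Y=\cT_\phi/\Gamma'$ is a smooth quasi-projective variety. We choose the collar so that $\cE_\phi\subset\cT_\phi^{<\delta(1)}\subset\cG$, and we write $\Cyl$ for the double mapping cylinder.

\begin{prop}\label{prop:pushout}
The space $P=\Cyl(\cT_\phi\leftarrow\cE_\phi\to\cG)$ is contractible.
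\end{prop}

\begin{proof}
Choose $\delta>0$ with $2\delta\le\delta(1)$ and $\cT_\phi^{<2\delta}\subset\cE_\phi$. Choose a $\Gamma'$-invariant open tubular neighborhood $U\subset N_1$ of $\cT_\phi$ whose deformation retraction $r_t$ onto $\cT_\phi$, with $r_0=\mathrm{id}$, changes lengths by a factor of at most $2$.

The set $N_1\setminus N_1^{<\delta}$ is compact modulo $\Gamma'$. Indeed, by Mumford's criterion the thick part of $\cT$ is covered by the mapping class group translates of one compact set, and only finitely many framings have $\nu\le1$ somewhere on that set. Since $\nu>0$ outside $U$, there is $\varepsilon\in(0,1]$ with
\[
 N_\varepsilon\subset U\cup\cT^{<\delta}.
\]
Put $P_0=\Cyl(\cT_\phi\leftarrow\cT_\phi^{<\delta}\to N_\varepsilon^{<\delta})$.

\medskip
\underline{Step 1: the inclusion $P_0\to P$ is null-homotopic.} The space
\[
 P_1=\Cyl\big(N_\varepsilon\cap U\leftarrow N_\varepsilon\cap U^{<\delta}\to N_\varepsilon^{<\delta}\big)
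\]
comes from an open cover of $N_\varepsilon$. It is thus homotopy equivalent to $N_\varepsilon$, and contractible by Lemma~\ref{lm:flow}.

Define $P_1\to P$ by $r_1$ on the left space and by the inclusion on the right space. On the cylinder, send $(X,t)$ to $(r_1X,2t)\in\cE_\phi\times[0,1]$ for $t\le\frac12$, and to $r_{2-2t}X\in N_1^{<2\delta}\subset\cG$ for $t\ge\frac12$. The composition $P_0\to P_1\to P$ is homotopic to the inclusion. This proves Step 1, and shows that $P$ is non-empty.

\medskip
\underline{Step 2: every sphere in $P$ can be homotoped into $P_0$.} By compactness, the sphere lies in $\Cyl(\cT_\phi\leftarrow\cE_\phi\to\cG\cap N_R)$ for some $R$. Put $R'=C(1+R)$, with $C\ge1$ as in Lemma~\ref{lm:graft}, and
\[
 \delta'=\min\big(\delta,\delta(R')\big)\,(\varepsilon/R')^4 .
\]
Take a subcollar $\cE'\subset\cT_\phi^{<\delta'}$ of $\cE_\phi$. The inclusion $\cE'\subset\cE_\phi$ is a homotopy equivalence, so we can move the sphere into $\Cyl(\cT_\phi\leftarrow\cE'\to\cG\cap N_R)$.

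Consider the homotopy $\Psi_t(X)=\Gr_{t\sh(X)}X$. It does not lengthen the curves of $\sigma(X)$. By Lemma~\ref{lm:graft}, it therefore maps $\cG\cap N_R$ into $\cG\cap N_{R'}$, and $\cE'$ into $N_{R'}^{<\delta'}$, for all $t\ge0$. For $t>\pi(3g-3+n)/\delta'$ it maps all of $\cG\cap N_R$ into $N_{R'}^{<\delta'}$. Apply $\Psi_t$ to the right space, and let a part of the cylinder follow the tracks of the points of $\cE'$. This moves the sphere into
\[
 \Cyl\big(\cT_\phi\leftarrow\cE'\to N_{R'}^{<\delta'}\big).
\]

Finally apply the retraction of Lemma~\ref{lm:flow} to the right space. It fixes $\cE'$, stays in $N_{R'}^{<\delta(R')}\subset\cG$, and ends in $N_\varepsilon^{<\delta}$. The sphere now lies in $P_0$.

\medskip
So $P$ is weakly contractible. It has the homotopy type of a CW complex, hence is contractible.
\end{proof}

\section{Homology above the middle degree}

From now on $\cT_\phi$ is non-empty, of dimension $d$. We use the projectivized space of multi-scale $k$-differentials, constructed in \cite{BCGGM} for $k=1$ and in \cite[Thm.~1.1, Prop.~1.2 and Sec.~3]{CMZ} for all $k$. It is a compact complex orbifold over $\overline\cM_{g,n}$, and it contains the stratum as the complement of a normal crossing divisor. We need two properties of an open boundary stratum $D$ of codimension $c$.

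\begin{enumerate}
\item[(a)] A point of $D$ is determined, up to finitely many choices, by its stable curve and by the relative scales of the differentials on the components within each level. Thus $D$ is finite over a closed subvariety of an algebraic torus bundle over a stratum of $\overline\cM_{g,n}$.
\item[(b)] The $c$ coordinates transverse to $D$ correspond to the horizontal nodes and the level passages. The loop for a horizontal node acts by a non-zero power of the twist about that node. The loop for the $i$-th level passage twists $\ell_i/\kappa_e$ times about each node $e$ crossing that passage, where $\ell_i>0$ depends only on $i$ and $\kappa_e>0$ only on $e$.
\end{enumerate}

The $c$ multitwists in (b) are independent. Indeed, a relation among them gives a function of the level that takes equal values at the two ends of each edge. Such a function is constant, since the dual graph is connected.

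\begin{prop}\label{prop:above}
The group $H_j(\cT_\phi,\cE_\phi;\ZZ)$ vanishes for $j>d$ and is free for $j=d$.
\end{prop}

\begin{proof}
The orbifold covering $\cT_\phi\to\cH_\phi$ extends to a covering $\widehat\cT$ of the real oriented blow-up of the boundary divisor. A finite group fixing a boundary point of a chart fixes an inward vector, and hence interior points. So $\widehat\cT$ is a manifold with corners. Its quotient by $\Gamma'$ is compact with interior $Y$. Comparing collars and applying Poincar\'e--Lefschetz duality, we get
\[
 H_j(\cT_\phi,\cE_\phi)\cong H_j(\widehat\cT,\partial\widehat\cT)\cong H_c^{2d-j}(\widehat\cT).
\]

Let $W$ be a connected open face of $\widehat\cT$ of codimension $c\ge0$. It covers an $(S^1)^c$-bundle over an open stratum $D$ of complex dimension $d-c$. Its points determine marked nodal curves, so it also covers a component of the pullback of this bundle to $D'$, the base change of $D$ to the Teichm\"uller space of these nodal curves. That Teichm\"uller space is Stein, so by (a) the space underlying $D'$ is Stein.

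By (b), the torus fibers unwrap completely in $W$. Hence $W$ is an $\RR^c$-bundle over an orbifold covering $D''$ of $D'$. No non-trivial finite group acts freely on $\RR^c$, so $D''$ is a manifold. It is Stein, because a complex space that is locally on a Stein base a disjoint union of finite branched coverings is Stein \cite{LeB}. By the Andreotti--Frankel theorem \cite{AF}, $W\simeq D''$ has the homotopy type of a CW complex of dimension at most $d-c$.

Now $H^i_c(W)$ is the homology of $W$ in degree $2d-c-i$, with coefficients in the orientation system. It therefore vanishes for $i<d$ and is free for $i=d$. The long exact sequences of the filtration by codimension give the same two properties for $H^i_c(\widehat\cT)$.
\end{proof}

\section{Ends of strata of 1-forms and quadratic differentials}

In this section $k\le2$. The unprojectivized stratum then has period coordinates in a space $V=V_\RR\otimes\CC$ of dimension $d+1$. The period of a saddle connection, defined up to sign, is a linear function that is real on $V_\RR$. We write $\sys$ for the length of a shortest saddle connection. For surfaces of finite area we will use the function $\Area/\sys^2$. In general we first need a substitute for the area.

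Call $z_i$ \emph{conical} if $m_i>-k$, and an \emph{infinite pole} otherwise. The \emph{core} is the convex hull of the conical points \cite{HKK}, \cite[Sec.~4]{Tah}. It is compact, and any set of non-crossing saddle connections extends to a triangulation of it, in which some edges may bound no triangle. Its complement consists of one disc around each infinite pole $q$. This disc is bounded by a chain of saddle connections whose \emph{corners} have angles at least $\pi$, measured in the disc. All the angles equal $\pi$ exactly when $q$ has order $-k$.

Orient this chain with the disc on its right, and pass to its universal cover. Let $x\mapsto x^+$ be the shift by one turn, and let $z(x)\in\CC$ be the developed position of $x$. Either $z(x^+)-z(x)$ is a constant $r_q$, or $z(x^+)+z(x)$ is constant, in which case we put $r_q=0$. Let $b_q(x)$ be the signed area enclosed by the developed arc from $x$ to $x^+$ and its chord. Differentiating in $x$ gives
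\begin{equation}\label{eq:b}
 b_q(x)-b_q(x')=\Im\big(\bar r_q\,(z(x)-z(x'))\big).
\end{equation}
For a large constant $C_0$, depending only on $g,k,\mu$, define
\[
 B=\Area(\text{core})+\sum_q\Big(C_0|r_q|^2+\max_{x\le y\le x^+}\big(C_0|z(y)-z(x)|^2-b_q(x)\big)\Big).
\]
By convexity, the maxima are attained at pairs of corners. Replacing each maximum by its value at a chosen pair of corners gives a Hermitian form on $V$, which we call a \emph{corner form} of the surface.

\begin{lm}\label{lm:proper}
Locally, $B$ is the maximum of finitely many Hermitian forms, and those attaining the maximum at a surface are corner forms of that surface. The function $F=\log(B/\sys^2)$ on $Y$ has compact sublevel sets.
\end{lm}

\begin{proof}
Under a small deformation a triangulation of the core persists, and so do the corners with angle greater than $\pi$. Each maximal straight piece of a boundary chain bends slightly, and is replaced in the new boundary by its outer convex envelope. This adds the same area to the core and to $b_q$. So the new corner forms are among the old ones. Only pairs $(x,y)$ that are maximizing before the deformation need to be considered, and we must check what happens if such a pair involves a corner of angle $\pi$.

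A pair with $z(y)=z(x)$ is never maximizing. Strict convexity along straight pieces then leaves one possibility: $y=x^+$, $r_q\ne0$, and $x$ lies on a straight piece parallel to $r_q$. All corners of that piece are then maximizing. If the linear function $-\Im(\bar r_qz)$ increases in the outward direction, we retain all corners of the piece, since after the deformation those maximizing this function lie on the envelope. This is always the situation when $q$ has order $-k$. If it increases inward, its maximum on the envelope is attained at an endpoint of the piece, and we retain only the two endpoints. This proves the first claim.

The number of boundary edges is bounded, so $|b_q|$ is at most a constant times the squared length of the longest edge around $q$. For large $C_0$, therefore, $B$ bounds both the area of the core and the squared lengths of its boundary edges. Normalize $\sys=1$. The $1$-neighborhood of the core has area at most $C(B+1)$. Every essential simple closed curve meets the core, and has length at least $1$ inside this neighborhood. So its extremal length is at least $1/(C(B+1))$. The stratum is closed in $\cM_{g,n}$, and Mumford's criterion proves the second claim.
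\end{proof}

\begin{lm}\label{lm:signature}
Let $W\subset V$ be the common kernel of the periods of some shortest saddle connections of a surface. If $C_0$ is large enough, there is a complex subspace $W_0\subset W$ such that every convex combination $H$ of corner forms of the surface is positive definite on $W_0$, and has at most $\dim_\CC W_0$ negative eigenvalues on $W$.
\end{lm}

\begin{proof}
Each corner form is the sum of $A_x=\Area(\text{core})-\sum b_q(x_q)$, of $C_0\sum|r_q|^2$, and of a positive semidefinite form. The form $A_x$ is a real combination of terms $\Im(\bar\gamma\gamma')$, with $\gamma,\gamma'$ periods, so it changes sign under complex conjugation.

By \eqref{eq:b}, all the $A_x$ have the same restriction to $W'=W\cap\{r_q=0\text{ for all }q\}$. This subspace is defined over $\RR$, so the restriction has equally many positive and negative eigenvalues. Let $W_0$ be the sum of a maximal positive subspace of $W'$ and a complement to $W'$ in $W$. The bound on negative eigenvalues follows. For large $C_0$, every $A_x+C_0\sum|r_q|^2$ is positive definite on $W_0$.

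Shortest saddle connections do not cross, so they belong to a triangulation of the core. The combinatorial type of this triangulation, with the signs of the gluings and the chosen edges, determines $V$, $W$, the $r_q$ and the $A_x$. There are finitely many such types, so one $C_0$ works for the whole stratum.
\end{proof}

\begin{prop}\label{prop:below}
For $k\le2$ the pair $(\cT_\phi,\cE_\phi)$ is $(d-1)$-connected.
\end{prop}

\begin{proof}
Choose $c$ so that $\{F\le c\}$ contains the complement of the collar in $Y$, and put $Y_0=\{F\le c+3\}$. We will construct a Morse function $f$ near $Y_0$ with $|f-F|<1$, whose critical points in $Y_0$ have index at most $d$.

This suffices. For a regular value $c'\in(c+1,c+2)$, the set $D=Y_0\cap\{f\le c'\}$ is a compact manifold built from its boundary by attaching handles of index at least $d$. So $(Y,Y\setminus\operatorname{int}D)$ is $(d-1)$-connected. The set $Y\setminus\operatorname{int}D$ lies between the collar and a subcollar. Hence $Y$ is $(d-1)$-connected relative to the collar, and this passes to the covering $\cT_\phi$.

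\medskip
\underline{Step 1: smoothing.} The cotangent line at a marked point has a Hermitian metric of positive curvature over $\cM_{g,n}$ \cite{TZ,Wol}. At a conical point $z_i$, the leading coefficient of the differential lies in the $(m_i+k)$-th power of this line. Let $\Phi$ be $-2/k$ times the logarithm of its norm. Then $\Phi$ is strictly plurisubharmonic on every affine slice of the period coordinates, and it drops by $\log|t|^2$ when the periods are multiplied by $t$.

Thus $\log B+\Phi$ and $-\log\sys^2-\Phi$ are functions on $Y$. Locally they are finite maxima of functions $\log B_i+\Phi$ and $-\log|\gamma_j|^2-\Phi$, where the $B_i$ are Hermitian forms and the $\gamma_j$ are periods. Cover $Y_0$ by the interiors of finitely many small closed balls. Outside each ball, smoothly interpolate its functions to a very negative constant, using a cutoff that vanishes exactly on the ball. Near $Y_0$ we obtain
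\[
 \log B+\Phi=\max_ip_i,\qquad-\log\sys^2-\Phi=\max_jp'_j,
\]
with finitely many smooth functions. Wherever one of them attains the maximum, it has the same 2-jet as $\log B_i+\Phi$ for a corner form $B_i$, or as $-\log|\gamma_j|^2-\Phi$ for a shortest saddle connection $\gamma_j$. Put
\[
 f_T=\frac1T\log\sum_ie^{Tp_i}+\frac{1-\varepsilon}T\log\sum_je^{Tp'_j}.
\]
For small $\varepsilon$ and large $T$, we have $|f_T-F|<1$ on $Y_0$. It remains to show that at each critical point in $Y_0$ the Hessian of $f_T$ is positive definite on a real subspace of dimension $d$. A $C^2$-small Morse perturbation of $f_T$ is then the required $f$.

\medskip
\underline{Step 2: the choice of $\varepsilon$.} Let $W$ and $H$ be as in Lemma~\ref{lm:signature}, formed from functions attaining the maxima at a point of $Y_0$. Work in the slice where one of the periods defining $W$ equals $1$, and put $m=\dim_\CC W$. We claim that for small $\varepsilon$ the real quadratic form
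\begin{equation}\label{eq:onW}
 2H/B+\varepsilon\Hess\Phi-\varepsilon^2(d\Phi)^2
\end{equation}
is positive definite on a real subspace $W_+\subset W$ of dimension $m$.

Only finitely many subspaces $W$ and sets of corner forms occur in our charts. By compactness, there is thus a uniform $\eta>0$ such that $2H/B\ge\eta|v|^2$ on $W_0$, and $\Hess\Phi(v)+\Hess\Phi(iv)\ge2\eta|v|^2$ on $W$. Put $m_0=\dim_\CC W_0$. If $2m_0\ge m$, take $W_+\subset W_0$.

Otherwise, the $H$-orthogonal complement of $W_0$ in $W$ contains a complex subspace $Z$ of dimension $m-2m_0$ on which $H\ge0$. The sum of the eigenspaces of $\Hess\Phi|_Z$ with eigenvalue less than $\eta$ contains no complex line. So $\Hess\Phi\ge\eta|v|^2$ on a real subspace $Z_+\subset Z$ of dimension $m-2m_0$. On $v_0+v_1\in W_0\oplus Z_+$, the form \eqref{eq:onW} is at least
\[
 \eta|v_0|^2+\varepsilon\eta|v_1|^2-O(\varepsilon)\,|v_0|\,(|v_0|+|v_1|)-O(\varepsilon^2)\,|v_1|^2 .
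\]
This is positive definite for uniformly small $\varepsilon$, so $W_+=W_0\oplus Z_+$ works. We fix such an $\varepsilon$.

\medskip
\underline{Step 3: the choice of $T$.} Let $(s_i)$ and $(t_j)$ be the probability vectors proportional to $(e^{Tp_i})$ and $(e^{Tp'_j})$. For covectors $\lambda_i$, put $\bar\lambda=\sum s_i\lambda_i$ and $\Var_s(\lambda)=\sum s_i(\lambda_i-\bar\lambda)^2$. In any chart $\Hess f_T=Q_T$, where
\[
 Q_\theta=\sum s_i\Hess p_i+\theta\Var_s(dp)+(1-\varepsilon)\Big(\sum t_j\Hess p'_j+\theta\Var_t(dp')\Big).
\]
For a fixed point and fixed weights, $Q_\theta$ increases with $\theta$.

Suppose the Hessian bound fails at critical points in $Y_0$ for a sequence $T\to\infty$. Pass to a subsequence along which the points and the weights converge. The limit weights are supported on functions attaining the maxima, and
\begin{equation}\label{eq:critical}
 \sum s_i\,dp_i+(1-\varepsilon)\sum t_j\,dp'_j=0 .
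\end{equation}
For a contradiction, it is enough to find a fixed $\theta$ for which the limit form $Q_\theta$ is positive definite on a subspace of dimension $d$.

Let $W$ be the common kernel of the $\gamma_j$ with $t_j>0$, and use the slice where one of them equals $1$. Put $H=\sum s_iB_i$ and $\lambda_i=d\log B_i$. Then
\[
 \sum s_i\Hess\log B_i=2H/B-\Var_s(\lambda)-\bar\lambda^2 .
\]
The $\gamma_j$ with $t_j>0$ are constant along $W$, so \eqref{eq:critical} gives $\bar\lambda=-\varepsilon\,d\Phi$ on $W$. Hence $Q_1|_W$ is the form \eqref{eq:onW}, and $Q_1$ is positive definite on $W_+$.

The kernel of $\Var_t(dp')$ is cut out by the covectors $d\log|\gamma_j|$ with $t_j>0$, since one of these is zero on the slice. It contains $W$. Its real codimension is at least $d-m$, because the $\gamma_j$ span $d-m$ independent complex linear functions on the tangent space of the slice. Choose a real subspace $W_1$ of dimension $d-m$ on which $\Var_t(dp')$ is definite. For large $\theta$ the form $Q_\theta$ is positive definite on $W_+\oplus W_1$, which has dimension $d$.
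\end{proof}

\begin{proof}[Proof of Main Theorem]
(1) By Proposition~\ref{prop:pushout} and Lemma~\ref{lm:nerve}, the space $P'=\Cyl(\cT_\phi\leftarrow\cE_\phi\xrightarrow{\sh}\cB_\phi)$ is contractible. Therefore
\[
 H_j(\cT_\phi,\cE_\phi)\cong H_j(P',\cB_\phi)\cong\widetilde H_{j-1}(\cB_\phi).
\]
This isomorphism is the boundary map followed by $\sh_*$, so it is equivariant.

If $\cT_\phi$ is empty, then $\cB_\phi=P'$ is contractible. If it is non-empty, then $H_*(\cT_\phi,\cE_\phi)\ne0$. Otherwise the Cartan--Leray spectral sequence would give $H_*(Y,\cE_\phi/\Gamma')=0$, although this group contains a fundamental class. So $\cB_\phi$ is not contractible in this case.

\medskip
(2) This is Proposition~\ref{prop:above}.

\medskip
(3) The connectivity is Proposition~\ref{prop:below}. Combined with (1) and (2), it shows that $\St_\phi$, in degree $d$, is the only non-zero homology group of the pair. Poincar\'e--Lefschetz duality and the Cartan--Leray spectral sequence, which applies rationally because the stabilizers are finite, give
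\[
 H^i(\cH_\phi;\QQ)\cong H_{2d-i}(\cH_\phi,\cE_\phi/\Gamma_\phi;\QQ)\cong H_{d-i}(\Gamma_\phi;\St_\phi\otimes\QQ).
\]
Finally, the contractible space $P'$ is obtained from $\cB_\phi$, up to homotopy, by attaching cells of dimension at least $d$. So $\cB_\phi$ is $(d-2)$-connected. For $d\ge3$ it is simply connected, and its reduced homology is free and concentrated in degree $d-1$. By the theorems of Hurewicz and Whitehead, it is homotopy equivalent to a wedge of $(d-1)$-spheres.
\end{proof}

\end{document}
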